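# Fixation in polylogarithmic time for the $N$-particle branching random walk with an arbitrary jump distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $N$-particle branching random walk, each of $N$ particles on the line has two offspring per generation, the offspring make independent jumps, and the $N$ rightmost are kept. We determine exactly which jump distributions give this system a short genealogy. Suppose that the jump distribution gives mass less than $1/2$ to the maximum of its support. Then, from any initial configuration, the whole population descends from a single ancestor after $(\log N)^C$ generations, where $C$ is an absolute constant. No assumption on tails, moments or regularity is made. For every other jump distribution, order $N$ generations can be needed. The proof shows that two families can coexist only if the front is almost deterministic, and then gives a general lower bound on the fluctuations of the front.

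## 1 Introduction

### 1.1 The $N$-BRW model

Let $X$ be a real random variable. The $N$-particle branching random walk ($N$-BRW) describes a population of $N$ particles on $\mathbb R$. In each generation every particle is replaced by two offspring, displaced from it by independent copies of $X$. The $N$ rightmost of the $2N$ offspring survive, and ties are broken uniformly at random. Position plays the role of fitness.

Without selection, a population of size $N$ needs order $N$ generations to descend from one individual. Brunet, Derrida, Mueller and Munier [6, 7] predicted that selection shortens this to a power of $\log N$. Penington, Roberts and Talyigás [12] confirmed this for samples from the population when $X\ge0$ has a regularly varying tail, and asked what happens for lighter tails. We prove a bound of this kind for every jump distribution for which it can hold.

### 1.2 Time scales

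Put $\ell=\lceil\log_2N\rceil$. The *fixation time* $\tau_N$ is the first time at which all particles descend from the same time-$0$ particle. A family at most doubles in each generation, so $\tau_N\ge\ell$.

Let $x_{\max}$ be the supremum of the support of $X$, and set
$$p_*=\mathbb P(X=x_{\max}).$$
In particular $p_*=0$ if $X$ is unbounded above or has no atoms.

### 1.3 The main result (in words)

*The following holds for large $N$.*

- *If $p_*<1/2$, then $\tau_N$ is at most of order $\ell^C$, with an exponential tail, uniformly in the initial configuration. The exponent $C$ is the same for all such distributions.*
- *If $p_*\ge1/2$ and all particles start at one point, then $\tau_N$ is at least of order $N$.*

So no fixed jump distribution has a worst-case fixation time between these two scales. In the first case it also follows that the shape of the population forgets its initial state in polylogarithmic time.

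### 1.4 Heuristic picture

After a truncation we may take the jumps in $[0,1]$, so that the population has diameter $O(\ell)$. Colour the initial particles red and blue, and let colours be inherited. The argument has four parts.

**A.** Good luck for red pushes red forward and blue back. The two colours are therefore negatively correlated. If both are almost certain to survive until time $T$, they stay within $O(\ell)$ of each other, and this forces the front to be almost deterministic. It is thus enough to show that the front fluctuates.

**B.** Define the *value* of a particle as its contribution to the expected position of the front at time $T$. When $p_*<1/2$, extra offspring have a total value of at least a negative power of $\ell$.

**C.** This value is passed along lines of descent. Exchanging two consecutive jumps of a line, so that the larger comes first, can only help it to escape selection. Lines are therefore repelled from the back of the population, and they carry a share of the value to the rightmost particle.

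**D.** If a single particle has appreciable value, then individual jumps affect the front, and the front fluctuates.

### 1.5 Optimality of the main result

The condition $p_*<1/2$ is necessary and sufficient, and $\log\tau_N$ has exact order $\log\log N$ under it. The exponent is far from optimal: the proof gives $C=6055$, and we have not tried to reduce it. For light tails, the predicted time scale for a sample is $\ell^3$. We neither prove that exponent nor identify a limiting coalescent.

### 1.6 Related work

**Heavy-tailed jumps.** For non-negative jumps with a regularly varying tail, Bérard and Maillard [2] found the scaling limit of the front. In the same setting, [12] shows that $N-o(N)$ particles share an ancestor between $\ell$ and $2\ell$ generations back, and that the genealogy of a sample is star-shaped. Both papers rely on the dominance of a few very large jumps.

**Light-tailed jumps.** Bérard and Gouéré [1] proved the $(\log N)^{-2}$ correction to the speed predicted in [5]. They also showed that it fails for Bernoulli jumps with $p_*\ge1/2$. The Bolthausen–Sznitman genealogy predicted in [6, 7] was established in [3] for branching Brownian motion with absorption, where particles do not interact. For the Brownian analogue of the $N$-BRW, Maillard [10] described the fluctuations of the front. For the same model, Berestycki and Zhao [4] proved a *lower* bound of order $(\log N)^3$ on the genealogical time, under a condition on the initial state. We know of no published polylogarithmic *upper* bound on coalescence times in the light-tailed $N$-BRW.

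**Intermediate tails.** The genealogy for stretched exponential tails is posed as an open problem in [12]; see also the thesis [13]. Theorem 2.1 covers these tails, as well as log-normal, slowly varying and arbitrarily irregular ones.

**Methods.** The coupling by rank and the diameter bound come from [1]. We use a two-colour version of that coupling, together with Harris's inequality [9]. Ghosh and Jahnel [8] use fluctuations of extremes to rule out coexistence in a different model of competing branching random walks. Bounding a variance from below by the effects of single variables is the method of [11, 14]. The idea that the few leading particles control the front goes back to [5].

### 1.7 Organisation of the paper

Section 2 states the results and reduces the theorem to three propositions. Section 3 contains the monotonicity arguments, including part A. Section 4 carries out parts B, C and D. Section 5 performs the truncation, and Section 6 proves the two additional results. Section 7 is a glossary.

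## 2 Genealogy result

### 2.1 Formal definition of the $N$-BRW

Take independent jumps $X_{i,b,t}$ distributed as $X$, and independent uniform labels $V_{i,b,t}\in[0,1]$, for $1\le i\le N$, $b\in\{1,2\}$ and $t\ge0$. The $b$th offspring of the $i$th highest particle at time $t$ makes the jump $X_{i,b,t}$ and receives the label $V_{i,b,t}$. Its *key* is the pair (position, label), and keys are ordered lexicographically. The $N$ offspring with the largest keys survive and are ranked by key.

We write $\mathcal X(t)$ for the positions at time $t$, and $L_t$ and $M_t$ for the smallest and largest of them. The highest particle is the *leader*, and $M_t-L_t$ is the *diameter*. The history up to time $t$ is $\mathcal F_t$. Initial configurations are deterministic.

### 2.2 Statement of the main result

**Theorem 2.1.** *There is an absolute constant $C$ with the following property. If $p_*<1/2$, then for all sufficiently large $N$, all initial configurations and all integers $j\ge1$,*
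$$\mathbb P(\tau_N>j\ell^C)\le e^{-j}.$$

By the Markov property, at any time $t\ge j\ell^C$ the whole population has a common ancestor at time $t-j\ell^C$ with probability at least $1-e^{-j}$.

**Proposition 2.2.** *If $p_*\ge1/2$, $N\ge4$, and all particles start at the same point, then $\mathbb P(\tau_N\le t)\le4t/N$ for all $t\ge0$.*

For the next statement we regard configurations as ordered vectors, and put $\operatorname{osc}(v)=\max_iv_i-\min_iv_i$.

**Corollary 2.3.** *In the setting of Theorem 2.1, let $\mathcal X$ and $\mathcal X'$ be two $N$-BRWs built from the same jumps $X_{i,b,t}$. For $t\ge j\ell^C$,*
$$\mathbb E\operatorname{osc}\big(\mathcal X'(t)-\mathcal X(t)\big)\le e^{-j}\operatorname{osc}\big(\mathcal X'(0)-\mathcal X(0)\big).$$

### 2.3 Notation

We use the following parameters throughout:
$$D=2\ell,\quad k=\ell^2,\quad \delta=\ell^{-4},\quad \eta=\ell^{-10},\quad w=\ell^{15},\quad n=\ell^{29},$$
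$$\varepsilon=\ell^{-83},\quad m=\ell^{168},\quad \lambda=\ell^{-250},\quad \zeta=\ell^{-252},\quad T_0=\ell^{2018}.$$
Inequalities between them are meant for large $N$.

For $t\ge1$, let $\mathcal C_t$ be the multiset of the $2N$ offspring positions at time $t$, before selection. When $t$ is clear, we index the offspring by $i\le 2N$ and write their positions as $z_i=p_i+X_i$, where $p_i$ is the position of the parent. The symbols $\tilde X$ and $X'$ denote copies of $X$ independent of everything else.

Suppose that the jumps lie in $[0,1]$. Then the number of particles at or above any level at least doubles in each step, until it reaches $N$. Hence $L_t$ is non-decreasing and $L_{t+\ell}\ge M_t$. If the initial diameter is at most $\ell$, it follows that
$$M_t-L_t\le D-1\qquad\text{for all }t\ge0. \tag{2.1}$$

### 2.4 Reformulation

Fix $q\in(0,1/2)$. A jump distribution on $[0,1]$, which may depend on $N$, is called *standard* if there is $x_0\in[0,1]$ such that:

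- **(S1)** $\mathbb P(X>x_0)\le q$;
- **(S2)** from every initial configuration of diameter at most $D$, we have $\mathbb P\big(M_n-M_0<(x_0+\delta)n\big)\le1/N$.

A *colouring* makes each initial particle red or blue, and offspring inherit the colour of their parent. Let $\mathcal E_t$ be the event that only one colour is present at time $t$.

**Proposition 2.4.** *Suppose that the jumps lie in $[0,1]$ and the initial diameter is at most $\ell$. For every colouring and every $T\ge1$,*
$$\operatorname{Var}(M_T)\le D^2+8T^2\,\mathbb P(\mathcal E_T).$$

**Proposition 2.5.** *Let $N$ be sufficiently large, depending only on $q$. For every standard distribution and every initial configuration of diameter at most $\ell$, there is $T\in[T_0,2T_0)$ with $\operatorname{Var}(M_T)\ge\ell^3$.*

Together these give, for standard distributions and initial diameter at most $\ell$,
$$\mathbb P(\mathcal E_{2T_0})\ge T_0^{-2}. \tag{2.2}$$
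In Section 5 we deduce the following from (2.2).

**Proposition 2.6.** *If $p_*<1/2$, then for all sufficiently large $N$, every initial configuration and every colouring, $\mathbb P(\mathcal E_{3T_0})\ge T_0^{-2}/4$.*

*Proof of Theorem 2.1.* By Proposition 2.6 and the Markov property, both colours are present at time $24jT_0^3$ with probability at most $(1-T_0^{-2}/4)^{8jT_0^2}\le e^{-2j}$. Now colour the initial particles by independent fair coins. If at least two of them have descendants at some time, then both colours are present at that time with conditional probability at least $1/2$. Hence $\mathbb P(\tau_N>24jT_0^3)\le2e^{-2j}\le e^{-j}$. Finally, $24T_0^3\le\ell^{6055}$. ∎

## 3 Monotonicity arguments

In this section the jumps lie in $[0,1]$ and the initial diameter is at most $\ell$.

### 3.1 A coupling for two colours

For finite multisets of positions or keys, write $c\preceq c'$ if $|c|\le|c'|$ and the $i$th largest element of $c$ is at most that of $c'$ for every $i\le|c|$. Monotonicity in a multiset refers to this order.

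We construct the coloured process from two independent arrays of jumps and labels, one for each colour. The $i$th highest red particle uses the entries $(i,\cdot,t)$ of the red array, and likewise for blue. This does not change the law of the process. We allow the construction to start from arbitrary finite multisets of red and blue offspring. If there are fewer than $N$ offspring, all of them survive.

**Lemma 3.1.** *At every time, the multiset of surviving red keys is increasing in the initial red offspring and in all red jumps and labels. It is decreasing in the corresponding blue quantities. The same holds with the colours exchanged.*

*Proof.* The $j$th highest red key survives exactly when $j\le N$ and it exceeds the $(N-j+1)$th highest blue key, if there is one. So raising the red offspring and lowering the blue offspring raises the red survivors and lowers the blue survivors. Branching preserves both comparisons, because jumps and labels are assigned by rank within each colour. The claim follows by induction. ∎

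With no blue particles, this is the monotone coupling of [1].

### 3.2 Coexistence: proof of Proposition 2.4

Harris's inequality [9] states that two events which are increasing functions of a family of independent real random variables are positively correlated. We apply it to the red variables and the negatives of the blue variables.

Let $M^{\rm r}$ and $M^{\rm b}$ be the highest red and blue positions at time $T$, with value $-\infty$ for an extinct colour. By Lemma 3.1, lower bounds on $M^{\rm r}$ and upper bounds on $M^{\rm b}$ are increasing events. By (2.1), the inequality $M^{\rm r}-M^{\rm b}>D$ implies $\mathcal E_T$.

Put $\kappa=\mathbb P(\mathcal E_T)$, and let $f$ be a median of $M_T$. By symmetry we may assume that $\mathbb P(M^{\rm r}\ge f)\ge1/4$. Harris's inequality gives
$$\mathbb P(M^{\rm r}\ge f)\,\mathbb P(M^{\rm b}<f-D)\le\kappa,$$
so $\mathbb P(M_T<f-D)\le4\kappa$. Similarly,
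$$\mathbb P(M^{\rm r}>f+D)\,\mathbb P(M^{\rm b}\le f)\le\kappa,$$
and the second factor is at least $1/2$. Exchanging the colours and adding, we get $\mathbb P(M_T>f+D)\le4\kappa$. Since $|M_T-f|\le T$, we conclude that $\mathbb E(M_T-f)^2\le D^2+8\kappa T^2$. ∎

### 3.3 The value of a particle

Fix a horizon $T$. For a non-empty finite multiset $c$ and $t\le T$, let $U_t(c)$ be the expectation of $M_T$ when the offspring at time $t$, before selection, are at the positions $c$. Thus $U_t(\mathcal C_t)=\mathbb E[M_T\mid\mathcal F_t]$. For $t<T$, put
$$W_t(c)=\mathbb E\,U_{t+1}(\text{offspring of }c).$$
This is the same quantity with the selection at time $t$ omitted, so $U_t(c)$ equals $W_t$ evaluated at the $N$ highest points of $c$. Both functions are increasing and commute with translations.

Let $\pi_t(g,c)$ be the probability that the leader at time $T$ descends from $g$, when the offspring at time $t$ are at $g\cup c$. By Lemma 3.1, $\pi_t$ is increasing in $g$ and decreasing in $c$.

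**Lemma 3.2.** $\displaystyle U_t(c\cup g)-U_t(c)=\int_{-\infty}^0\pi_t(g+h,c)\,dh.$

*Proof.* Use the construction of Section 2.1, started from $c\cup(g+h)$, and fix all jumps and labels. Then $M_T$ is a continuous function of $h$. Every position has the form $y$ or $y+h$, with $y$ in a finite set that does not depend on $h$.

For all but finitely many $h$, no position of the first form equals one of the second. Near such an $h$ the genealogy does not change, and $dM_T/dh$ is the indicator that the leader descends from $g$. For very negative $h$, the points of $g$ have no effect on $M_T$. Now integrate in $h$ and take expectations. ∎

Lemma 3.2 has two consequences.

- **Convexity.** The function $h\mapsto U_t(c\cup(g+h))$ is convex. Raising $g$ by $h>0$ gains at least $h\,\pi_t(g,c)$.
- **Diminishing returns.** The gain from adding a group of points to $c$, or from raising that group, is decreasing in $c$. So adding several points gains at most the sum of the individual gains, and deleting several points loses at least the sum of the individual losses.

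The function $W_t$ inherits diminishing returns from $U_{t+1}$.

For $1\le t\le T$, define the value of an extra particle at $y$, the value of offspring $i$, and the largest value:
$$u_t(y)=U_t(\mathcal C_t\cup\{y\})-U_t(\mathcal C_t),\qquad r_t(i)=U_t(\mathcal C_t)-U_t(\mathcal C_t\setminus\{z_i\}),\qquad \varrho_t=\max_ir_t(i).$$
For $t<T$, also put $u_t^+(y)=W_t(\mathcal X(t)\cup\{y\})-W_t(\mathcal X(t))$.

**Lemma 3.3.** *For $N\ge9$ the following hold, with $t<T$ in (c) and (d).*

*(a) The function $u_t$ is increasing, $0\le u_t(y)\le(y-L_t)_+$, and $u_t(y)\le r_t(i)$ if $y\le z_i$. If $z_i\ge z_j$, then $0\le r_t(i)-r_t(j)\le z_i-z_j$; in particular $\varrho_t$ is the value of the leader. Moreover, $\sum_ir_t(i)\le D$.*

*(b) For every $\mathcal F_{t-1}$-measurable set $A\subseteq\mathbb R$,*
$$\mathbb E[u_t(p_i+\tilde X);\,p_i+\tilde X\in A\mid\mathcal F_{t-1}]\le\mathbb E[r_t(i);\,z_i\in A\mid\mathcal F_{t-1}].$$

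*(c) We have $u_t(y)\le u_t^+(y)\le u_t(y)+3D/N$, and $u_t^+(y)\le2\,\mathbb E[u_{t+1}(y+\tilde X)\mid\mathcal F_t]$.*

*(d) We have $\varrho_t\le W_t(\mathcal X(t))-W_t(\mathcal X(t)\setminus\{M_t\})\le\varrho_t+3D/N$.*

*Proof.* (a) Raising one point by $h$ raises $U_t$ by an amount in $[0,h]$, and adding a point at or below $L_t$ changes nothing. Together with diminishing returns, this gives every claim except the last. For the last, note that killed offspring have value zero. The sum over the survivors is at most the loss from deleting all of them. That deletion leaves $N$ points, each within $D$ of $M_t$ by (2.1), so the loss is at most $D$.

(b) The value $u_t(y)$ is at most the gain from adding $y$ to $\mathcal C_t\setminus\{z_i\}$. Given $\mathcal F_{t-1}$, this multiset is independent of $X_i$. So we may replace $\tilde X$ by $X_i$ in that gain, which then becomes $r_t(i)$.

(c), (d) We first claim that if $c\subseteq\mathcal X(t)$, $|c|\ge N-1$ and $y\le L_t$, then
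$$W_t(c\cup\{y\})-W_t(c)\le3D/N. \tag{3.1}$$
To see this, delete all but $\lceil N/2\rceil$ points of $c$. The remaining points have at least $N$ offspring, all at or above $L_t$, so by (2.1) the loss is at most $D$. Now restore the deleted points one at a time. There are at least $N/3$ of them, and each gains at least the left side of (3.1). This proves the claim.

Selection applied to $\mathcal X(t)\cup\{y\}$ removes one point, which lies at or below $L_t$. Selection applied to $\mathcal C_t\setminus\{M_t\}$ gives $\mathcal X(t)\setminus\{M_t\}$ together with one point at or below $L_t$. So (3.1) and diminishing returns give (d) and the first part of (c). Finally, $u_t^+(y)$ is the expected gain from adding the two offspring of $y$ to $\mathcal C_{t+1}$, which is at most the sum of their individual gains. ∎

## 4 Fluctuations of the front: proof of Proposition 2.5

Fix a standard distribution and an initial configuration of diameter at most $\ell$. Take $N$ large enough that $N(2q)^k\le N^{-3}$.

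Since $n$ divides $T_0$, condition (S2) gives $\mathbb E[M_{2T_0}-M_{T_0}]\ge(x_0+\delta/2)T_0$. We can therefore fix a horizon $T\in[T_0,2T_0)$ with
$$\mathbb E[M_{T+1}-M_T]\ge x_0+\delta/2. \tag{4.1}$$

### 4.1 Extra offspring have value

For $1\le t\le T$, put
$$\omega_t=\mathbb E\sum_{i=1}^{2N}u_t(p_i+\tilde X).$$
By Lemma 3.3,
$$\omega_t\le D,\qquad\text{and}\qquad\mathbb E\sum_{z\in\mathcal X(t)}u_t(z)\le\omega_{t+1}\quad\text{for }t<T. \tag{4.2}$$

**Lemma 4.1.** $\sum_{t=1}^{T-n}\omega_t\ge\ell^{-23}T$.

*Proof.* By splitting time into disjoint windows, it suffices to show that for $k\le t<T$,
$$\sum_{s=t-k+1}^{t+1}\omega_s\ge\eta^2/2. \tag{4.3}$$
By (S1), the expected number of time-$t$ particles whose last $k$ ancestral jumps all exceed $x_0$ is at most $N(2q)^k\le N^{-3}$.

**Case 1:** $\mathbb P(X\ge x_0+\eta)\ge\eta$. Consider an offspring $i$ at time $s$ with $X_i\le x_0$. Adding a point at $p_i+x_0+\eta$ gains at least as much as raising $z_i$ to that position. By convexity,
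$$u_s(p_i+x_0+\eta)\ge\eta\,\pi_s(\{z_i\},\mathcal C_s\setminus\{z_i\}).$$
Hence $\omega_s$ is at least $\eta^2$ times the probability that the time-$s$ ancestor of the final leader made a jump of at most $x_0$. The sum of these probabilities over $t-k<s\le t$ is at least $1-N^{-3}$. This gives (4.3).

**Case 2:** $\mathbb P(X\ge x_0+\eta)<\eta$. Put $h=x_0+\eta$, and call a jump *big* if it exceeds $h$.

Let $g$ be an independent set of offspring of $\mathcal X(t)$. Replacing $\mathcal C_t$ by $g$ inserts one extra generation, so $\mathbb E\,U_t(g)=\mathbb E M_{T+1}$. Also,
$$U_t(g)=h+U_t(g-h)\le h+U_t(\mathcal C_t)+\sum_{y\in g}u_t(y-h).$$
By (4.1),
$$\delta/2-\eta\le2\,\mathbb E\sum_{z\in\mathcal X(t)}u_t(z+\tilde X-h). \tag{4.4}$$
The event that $\tilde X$ is not big contributes at most $2\omega_{t+1}$ to the right side, by (4.2).

To handle the rest, let $S_s^j$ be the set of time-$s$ particles whose last $j$ ancestral jumps were big and whose preceding jump was not. Put
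$$\alpha_s^j=2\,\mathbb E\sum_{z\in S_s^j}u_s(z+\tilde X-h)\mathbf 1_{\{\tilde X>h\}}.$$
If $z\in S_s^0$, then $z-h$ is at most the position of the parent of $z$. Hence $\alpha_s^0\le2\omega_s$. We claim that
$$\alpha_{s+1}^{j+1}\le\frac{\alpha_s^j+6D\eta}{1-\eta}. \tag{4.5}$$

Each particle of $S_{s+1}^{j+1}$ is an offspring, with a big jump, of some $z\in S_s^j$. Fix $z$ and one of its offspring $i$, and condition on $\mathcal F_s$, on $\tilde X$ and on the other jumps. Let $\Phi(x',x)$ denote the quantity $\mathbf 1_{\{x'>h\}}u_{s+1}(z+x'+\tilde X-h)$, computed with $X_i=x$.

By diminishing returns, the increments of $\Phi$ in $x'$ are decreasing in $x$. Thus $\Phi(x,x)+\Phi(x',x')\le\Phi(x',x)+\Phi(x,x')$, and so $\mathbb E\Phi(X_i,X_i)\le\mathbb E\Phi(X',X_i)$. Summing over $z$ and its two offspring gives
$$\alpha_{s+1}^{j+1}\le2\,\mathbb E\sum_{z\in S_s^j}\mathbf 1_{\{X'>h\}}\cdot2\,u_{s+1}(z+X'-h+\tilde X)\mathbf 1_{\{\tilde X>h\}}. \tag{4.6}$$
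Next, consider the event that exactly one of the two offspring of a point $y$ makes a big jump. Together with Lemma 3.3(c), this shows that
$$2(1-\eta)\,\mathbb E[u_{s+1}(y+\tilde X);\tilde X>h\mid\mathcal F_s]\le u_s^+(y)\le u_s(y)+3D/N.$$
Insert this in (4.6) with $y=z+X'-h$. Since $|S_s^j|\le N$ and $\mathbb P(X'>h)\le\eta$, we obtain (4.5).

Iterating (4.5) gives $\alpha_t^j\le4\omega_{t-j}+12D\eta k$ for $j<k$. Particles whose last $k$ jumps were all big contribute at most $2DN^{-3}$ to (4.4). Therefore
$$\delta/2-\eta\le2\omega_{t+1}+4\sum_{j<k}\omega_{t-j}+12D\eta k^2+2DN^{-3}.$$
As $12D\eta k^2=24\ell^{-5}$, the sum in (4.3) is at least $\delta/16\ge\eta^2/2$. ∎

### 4.2 Random walks in a strip

For a path $\gamma$, write $\xi_s=\gamma_s-\gamma_{s-1}$ and $\Delta_s=\xi_s-\xi_{s+1}$. For a finite measure $Q$, write $Q(f)$ for the integral of $f$ and $|Q|$ for the total mass.

The next lemma says that a walk confined to a strip either has nearly constant increments or often comes close to the upper boundary.

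**Lemma 4.2.** *Let $I_0,\dots,I_n$ be intervals of length at most $D-1$, where $I_s$ contains its right endpoint $\theta_s$. Take a random walk with i.i.d. increments in $[0,1]$ and any finite initial measure. Restrict its law to the paths with $\gamma_s\in I_s$ for all $s$, and multiply by a bounded non-negative function of $\gamma_n$. Call the resulting measure $Q$, and put $B_s=\{\gamma_{s-1}+\xi_{s+1}>\theta_s\}$. Then*
$$\sum_{v=w}^{n-w}Q(\Delta_v^2)\le\Big(\frac{2nD^2}{w}+2Dw\Big)|Q|+4Dw\sum_{s=1}^{n-1}Q(B_s).$$

*Proof.* We may assume that $|Q|=1$. Exchanging $\xi_s$ and $\xi_{s+1}$ preserves the law of the unrestricted walk, changes only $\gamma_s$, and reverses the sign of $\Delta_s$. If $\Delta_s<0$ it raises $\gamma_s$, and outside $B_s$ the new path is still in the strip.

Let $\psi$ be a function which does not depend on $\gamma_s$ and takes values in $[0,2D]$ on paths in the strip. The exchange shows that $Q((\Delta_s)_-\psi;B_s^c)\le Q((\Delta_s)_+\psi)$. Hence
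$$Q(\Delta_s\psi)\ge-2D\,Q(B_s). \tag{4.7}$$

Fix $v\in[w,n-w]$ and put $\psi_v=\gamma_v-Q(\gamma_v)+D$. For $s\ne v$, apply (4.7) to $\psi_v$. For $s=v$, apply it to $\psi_v-\Delta_v/2$, which depends only on $\gamma_{v-1}$ and $\gamma_{v+1}$. This gives
$$Q(\Delta_s\psi_v)\ge\tfrac12Q(\Delta_v^2)\mathbf 1_{\{s=v\}}-2D\,Q(B_s).$$
Multiply by $(w-|s-v|)_+$ and sum over $s$. Since
$$\sum_s(w-|s-v|)_+\Delta_s=2\gamma_v-\gamma_{v-w}-\gamma_{v+w}=:\Gamma_v,$$
we get
$$\frac w2Q(\Delta_v^2)-2D\sum_s(w-|s-v|)_+Q(B_s)\le\operatorname{Cov}_Q(\Gamma_v,\gamma_v)+D\,Q(\Gamma_v).$$
The variables $\Gamma_v$ and $\gamma_v$ lie in intervals of lengths $4D$ and $D$, so the covariance is at most $D^2$. The sum $\sum_v\Gamma_v$ telescopes, and it is at most $w^2$ because $0\le\gamma_v-\gamma_{v-w}\le w$. Summing over $v$ and multiplying by $2/w$ proves the lemma. ∎

### 4.3 The leader has value

**Lemma 4.3.** $\sum_{t=1}^{T-1}\mathbb E\varrho_t\ge\lambda T$.

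*Proof.* We follow the value of a fictitious copy of the population, which moves through the real population without affecting it.

*Step (i): good times.* Put
$$\mu_t(y)=\sum_i\mathbb P(z_i\ge y\mid\mathcal F_{t-1}),\qquad\theta_t=\sup\{y:\mu_t(y)\ge m\}.$$
By left-continuity, $\mu_t(\theta_t)\ge m\ge\mu_t(\theta_t+)$. Call $t$ *good* if both of the following hold:

- at most $2m$ offspring lie strictly above $\theta_t$;
- for every $y\le\theta_t$, at least $(1-2\varepsilon)\mu_t(y)$ offspring lie at or above $y$.

At a good time, $\theta_t\le M_t$.

By Chernoff's bound, the first condition fails with probability at most $e^{-m/3}$. For the second, take an integer $j\in[m,2N]$ and put $y_j=\sup\{y:\mu_t(y)\ge j\}$. The probability that fewer than $(1-\varepsilon)j$ offspring lie at or above $y_j$ is at most $e^{-\varepsilon^2j/2}\le e^{-\ell^2/2}$. If this happens for no $j$, then the second condition holds, by taking $j=\lfloor\mu_t(y)\rfloor$. So each time is good with probability at least $1-N^{-3}$.

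*Step (ii): the fictitious population.* Fix $0\le t_0\le T-n-1$ and put $t_1=t_0+n$. We define $\mathcal F_s$-measurable measures $\nu_s$ on paths $(\gamma_{t_0},\dots,\gamma_s)$.

Let $\nu_{t_0}$ be the counting measure of $\mathcal X(t_0)$. Obtain $\nu_s'$ from $\nu_{s-1}$ by appending an increment with the law of $X$ and doubling the mass. If $s$ is good, let $\nu_s$ be the restriction of $\nu_s'$ to $\{L_s<\gamma_s\le\theta_s\}$. Otherwise let $\nu_s=0$.

We claim that for all increasing $f\ge0$,
$$\nu_s(f(\gamma_s))\le(1-2\varepsilon)^{-(s-t_0)}\sum_{z\in\mathcal X(s)}f(z). \tag{4.8}$$
It suffices to take $f=\mathbf 1_{[y,\infty)}$. If (4.8) holds at time $s-1$, then
$$\nu_s'(\gamma_s\ge y)\le(1-2\varepsilon)^{-(s-1-t_0)}\mu_s(y).$$
For $L_s<y\le\theta_s$, the claim now follows from goodness, since every offspring above $L_s$ survives. For $y>\theta_s$ it is trivial, and for $y\le L_s$ it follows by letting $y\downarrow L_s$.

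For $s\le t_1$, the constant in (4.8) is at most $1+4n\varepsilon\le2$.

*Step (iii): approximate conservation of value.* We write $\nu_s(u_s)$ for $\nu_s(u_s(\gamma_s))$. Passing from $\nu_s'$ to $\nu_s$ removes three kinds of paths.

- Paths ending at or below $L_s$ have value zero.
- Paths ending above $\theta_s$ have expected total value at most $2\,\mathbb E\sum_{i:z_i>\theta_s}r_s(i)\le4m\,\mathbb E\varrho_s+2DN^{-3}$. Here we used (4.8) and Lemma 3.3(a),(b).
- Paths removed because $s$ is not good have expected total value at most $4N\cdot D\cdot N^{-3}$.

Thus
$$\mathbb E[\nu_s'(u_s)-\nu_s(u_s)]\le e_s:=4m\,\mathbb E\varrho_s+1/N.$$
Put $e=\sum_{s=t_0+1}^{t_1}e_s$, and define the random measure $Q=u_{t_1}(\gamma_{t_1})\,\nu_{t_1}$.

By Lemma 3.3(c), the branching step does not decrease the expected value of any set of paths. Let $t_0<s\le s'\le t_1$, and let $A$ be a set of paths determined by $\mathcal F_s$ and $(\gamma_{t_0},\dots,\gamma_s)$. Then
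$$\mathbb E\,\nu_{s'}(u_{s'};A)\ge\mathbb E\,\nu_s(u_s;A)-\sum_{v=s+1}^{s'}e_v. \tag{4.9}$$
Since $\mathbb E\,\nu'_{t_0+1}(u_{t_0+1})=\omega_{t_0+1}$, it follows that
$$\mathbb E\,\nu_s(u_s)\ge\omega_{t_0+1}-\sum_{v=t_0+1}^se_v. \tag{4.10}$$

Define $d=\mathbb E|Q|-\omega_{t_0+1}+e$, which is non-negative by (4.10). By (4.8), Lemma 3.3(a) and (4.2),
$$|Q|\le2D,\qquad d\le\omega_{t_1+1}-\omega_{t_0+1}+4n\varepsilon D+e. \tag{4.11}$$
Now apply (4.9) with $s'=t_1$ to the complement of $A$, and use (4.10). This gives
$$\mathbb E\,Q(A)\le\mathbb E\,\nu_s(u_s;A)+d. \tag{4.12}$$

*Step (iv): two small sets of paths.* For $t_0<s<t_1$, let $B_s=\{\gamma_{s-1}+\xi_{s+1}>\theta_s\}$. By (4.8),
$$\nu_{s+1}(B_s)\le4\,\nu_{s-1}\big(\mathbb P(\gamma_{s-1}+X>\theta_s)\big)\le4\mu_s(\theta_s+)\le4m,$$
where the probability is over $X$ only. Under $\nu_{s+1}$ we have $\gamma_{s+1}\le M_{s+1}$, and so $u_{s+1}(\gamma_{s+1})\le\varrho_{s+1}$. By (4.12),
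$$\mathbb E\,Q(B_s)\le d+e. \tag{4.13}$$

Say that there is a *run at $s$* if $\xi_s,\dots,\xi_{s+k-1}$ all exceed $x_0$. The $\nu_{s+k-1}$-mass of such paths is at most $2N(2q)^k$, and $u_{s+k-1}\le D$ on them. By (4.12) again,
$$\mathbb E\,Q(\text{run at }s)\le d+e. \tag{4.14}$$

*Step (v): applying Lemma 4.2.* By (S2), outside an event of probability $1/N$, $Q$-almost every path satisfies
$$\sum_{s=t_0+1}^{t_1}(\xi_s-x_0)\ge\delta n-D.$$
If there is no run at $s$, then $\xi_s-x_0\le|\Delta_s|+\dots+|\Delta_{s+k-2}|$.

Let $J$ be the number of runs, and let sums over $v$ range over $[t_0+w,t_1-w]$. Discarding at most $2w+k$ values of $s$ near the two ends, we find $\delta n/2\le J+k\sum_v|\Delta_v|$. Since $k|\Delta_v|\le\delta/4+\ell^8\Delta_v^2$, this gives
$$\delta n/4\le J+\ell^8\sum_v\Delta_v^2.$$

Given the real process, $Q$ is either zero or of the form in Lemma 4.2. Integrate the last inequality against $Q$, apply that lemma, and take expectations using (4.11), (4.13) and (4.14):
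$$\frac{\delta n}4\Big(\mathbb E|Q|-\frac{2D}N\Big)\le n(d+e)+\ell^8\Big(\frac{2nD^2}w+2Dw\Big)\mathbb E|Q|+4\ell^8Dwn(d+e).$$
The coefficient of $\mathbb E|Q|$ on the right is $12\ell^{-5}n\le\delta n/8$. Also $4\ell^8Dw=8\ell^{24}$ and $e\ge n/N$. It follows that $\mathbb E|Q|\le\ell^{29}(d+e)=n(d+e)$. With (4.10) and (4.11), this yields
$$\omega_{t_0+1}\le n\big(\omega_{t_1+1}-\omega_{t_0+1}+4n\varepsilon D+3e\big).$$

Finally, sum over $t_0$. The differences telescope, and Lemma 4.1 gives
$$\ell^{-23}T\le n^2D+4n^2\varepsilon DT+3n^2\Big(4m\sum_{t=1}^{T-1}\mathbb E\varrho_t+\frac TN\Big).$$
Here $4n^2\varepsilon D=8\ell^{-24}$, and the terms not involving $\varrho$ total at most half of the left side. As $n^2m=\ell^{226}$, we obtain $\sum_t\mathbb E\varrho_t\ge\ell^{-249}T/24\ge\lambda T$. ∎

### 4.4 Proof of Proposition 2.5

Put $\sigma_t^2=\operatorname{Var}(U_t(\mathcal C_t)\mid\mathcal F_{t-1})$. Since $U_t(\mathcal C_t)$ is a martingale, $\operatorname{Var}(M_T)=\sum_{t=1}^T\mathbb E\sigma_t^2$.

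Let $x_*=\inf\{x:\mathbb P(X\le x)\ge\zeta\}$, so that $\mathbb P(X<x_*)\le\zeta\le\mathbb P(X\le x_*)$.

**Case 1:** $\mathbb P(X\ge x_*+\zeta)\ge\zeta$. In this case the jumps of the leader's offspring produce the variance.

Condition on $\mathcal F_t$, where $1\le t<T$. Let $G(x_1,x_2)$ be the expected gain in $U_{t+1}$ from adding the leader's two offspring, with jumps $x_1$ and $x_2$, to the other $2N-2$ offspring. Then $\sigma_{t+1}^2\ge\operatorname{Var}G(X_1,X_2)$. The mean $\bar G$ of $G(X_1,X_2)$ is at least $\varrho_t$, by Lemma 3.3(d).

The function $g(x)=G(x,x)$ is convex, and $g(x_*-D)=0$ by (2.1). Hence
$$g(x_*+\zeta)-g(x_*)\ge\zeta g(x_*)/D.$$
Each of the events $\{X_1,X_2\le x_*\}$ and $\{X_1,X_2\ge x_*+\zeta\}$ has probability at least $\zeta^2$.

If $g(x_*)\ge\bar G/2$, then comparing these two events gives $\operatorname{Var}G\ge\zeta^4(\zeta\bar G/2D)^2$. If $g(x_*)<\bar G/2$, the first event alone gives $\operatorname{Var}G\ge\zeta^2\bar G^2/4$. In both situations $\sigma_{t+1}^2\ge\zeta^6\varrho_t^2/(4D^2)$. By Lemma 4.3 and the Cauchy–Schwarz inequality,
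$$\operatorname{Var}(M_T)\ge\frac{\zeta^6\lambda^2T}{4D^2}=\frac{T}{16\,\ell^{2014}}\ge\ell^3.$$

**Case 2:** $\mathbb P(X\ge x_*+\zeta)<\zeta$. Now typical jumps are almost deterministic, and the variance comes from rare jumps that take the lead. Call $t$ a *record time* if $M_t>M_{t-1}+x_*+\zeta$.

Suppose that $t+1$ is not a record time, and that both offspring of the time-$t$ leader jump at least $x_*$. Then both lie within $\zeta$ of $M_{t+1}$. By Lemma 3.3(a), each has value at least $\varrho_{t+1}-\zeta$.

On the other hand, by diminishing returns and Lemma 3.3(d), the sum of their values has conditional expectation at most $\varrho_t+3D/N$. The condition on their jumps fails with probability at most $2\zeta$. Hence
$$\mathbb E[\varrho_{t+1};\,t+1\text{ is not a record time}]\le\tfrac12\mathbb E\varrho_t+3\zeta D.$$
Summing over $t$ and using Lemma 4.3, we get
$$\sum_{t=1}^T\mathbb E[\varrho_t;\,t\text{ is a record time}]\ge\lambda T/2-D-3\zeta DT\ge\lambda T/3. \tag{4.15}$$

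Now condition on $\mathcal F_{t-1}$. Put $\theta_t'=\sup\{y:\mu_t(y)\ge1/\zeta\}$ and
$$A_i=\{z_i>\max(\theta_t',\,M_{t-1}+x_*+\zeta)\}.$$
The event $A_i$ depends only on $X_i$. Moreover, $\mathbb P(A_i)\le\zeta$ and $\sum_i\mathbb P(A_i)\le1/\zeta$.

With probability at least $1-\zeta$, at least $1/(2\zeta)$ offspring lie at or above $\theta_t'$. If this holds and $M_t\le\theta_t'$, then all of them lie at $M_t$, so $\varrho_t\le2\zeta D$ by Lemma 3.3(a). If instead $M_t>\theta_t'$ and $t$ is a record time, then $A_i$ occurs for the leader.

Write $g_i=\mathbb E[r_t(i)\mid\mathcal F_{t-1},X_i]$. With all expectations still conditional on $\mathcal F_{t-1}$,
$$\begin{aligned}\mathbb E[\varrho_t;\text{record}]&\le3\zeta D+\sum_i\mathbb E[g_i;A_i]\\&=3\zeta D+\sum_i\mathbb P(A_i)\,\mathbb Eg_i+\sum_i\operatorname{Cov}(g_i,\mathbf 1_{A_i})\\&\le4\zeta D+\Big(\zeta^{-1}\sum_i\operatorname{Var}g_i\Big)^{1/2}.\end{aligned}$$
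Up to an additive constant, $g_i$ is the conditional expectation of $U_t(\mathcal C_t)$ given $X_i$. The jumps are independent, so $\sum_i\operatorname{Var}g_i\le\sigma_t^2$.

By (4.15) and the Cauchy–Schwarz inequality, $\lambda T/4\le(\zeta^{-1}T\operatorname{Var}(M_T))^{1/2}$. Thus $\operatorname{Var}(M_T)\ge\zeta\lambda^2T/16\ge\ell^3$. ∎

## 5 General jump distributions: proof of Proposition 2.6

### 5.1 Preliminary estimates

**Lemma 5.1.** *Suppose that $K>0$ and $\mathbb P(X\ge-K)\ge8/9$. For $N$ larger than an absolute constant, and any initial configuration, the following hold.*

*(a) With probability at least $1-e^{-N/2}$, at least $N$ jumps in the first step are at least $-K$, and hence $L_1\ge L_0-K$.*

*(b) $\mathbb P(L_{6\ell}\ge M_0-6\ell K)\ge1/2$.*

*(c) If also $X\le a$, where $a\ge K$, then $\mathbb P(M_{6\ell}-L_{6\ell}>12\ell a)\le2/N$.*

*Proof.* Part (a) is Hoeffding's inequality.

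For (b), count the particles at or above $M_0-tK$ at time $t$. This count dominates the Markov chain given by $Z_0=1$ and $Z_{t+1}=\min(N,B)$, where $B$ is binomial with parameters $2Z_t$ and $8/9$. For (c), count the particles at or above $M_t-2at$. This count dominates the same chain, modified so that it never falls below $1$.

Put $f(z)=\mathbf 1_{\{1\le z<N\}}/(z+1)$. If $1\le Z_t=z<N$, then
$$\mathbb E\frac1{B+1}\le\frac9{8(2z+1)}\le\frac34f(z).$$
If $Z_t=N$, then $Z_{t+1}<N$ with probability at most $e^{-N/2}$. So for both chains,
$$\mathbb Ef(Z_{6\ell})\le(3/4)^{6\ell}+4e^{-N/2}\le2N^{-2},$$
and therefore $\mathbb P(1\le Z_{6\ell}<N)\le2/N$. This proves (c).

For the first chain, $\mathbb E[64^{-B}\mid Z_t]=64^{-Z_t}$. Hence $\mathbb P(Z_{6\ell}=0)\le1/64+6\ell\cdot64^{-N}$, and (b) follows. ∎

From now on we fix $X$ with $p_*<1/2$, and fix $K\ge1$ with $\mathbb P(X\ge-K)\ge9/10$. The next lemma is the only place where the condition on $p_*$ is used. Let $S_j$ denote a sum of $j$ independent copies of $X$.

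**Lemma 5.2.** *There are real numbers $x_1<y$ and an integer $n_0$ such that*
$$\mathbb P(X>x_1)<1/2\qquad\text{and}\qquad2^{n_0}\,\mathbb P(S_{n_0}\ge yn_0)\ge2.$$

*Proof.* Put $\bar x=\sup\{x:\mathbb P(X\ge x)\ge1/2\}$. Then $\bar x\ge-K$ and $\beta:=\mathbb P(X\ge\bar x)\ge1/2$. Since $p_*<1/2$, we have $\mathbb P(X>\bar x)>0$. So we can choose
$$\bar x<x_1<y<\mathbb E[X\mid X\ge\bar x],$$
and then $\mathbb P(X>x_1)<1/2$.

Put $\beta'=\mathbb P(-K\le X<\bar x)$. Consider the event that all of $j$ jumps are at least $-K$, and at most one is below $\bar x$. Its probability is $\beta^j+j\beta^{j-1}\beta'$. Either $\beta>1/2$ or $\beta'>0$, so $2^j$ times this probability tends to infinity. Conditionally on the event, $S_j\ge yj$ with probability tending to one, by the law of large numbers. ∎

We take $q=\mathbb P(X>x_1)$, and define
$$b=\max\Big(K,\ \inf\{x:\mathbb P(X>x)\le1/(N\ell)\}\Big),\qquad a=30\ell b.$$
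Then $\mathbb P(X>b)\le1/(N\ell)$. If $b>K$, we also have $\mathbb P(X\ge b)\ge1/(N\ell)$. For large $N$, Lemma 5.1 applies to $X$ conditioned to be at most $b$, and to $X$ conditioned to be at most $a$.

### 5.2 Takeover by a single jump

Suppose first that $\mathbb P(X>a)>1/(12NT_0)$. Consider the event that exactly one jump in step $6\ell+1$ exceeds $a$, and that every other jump in the first $12\ell+1$ steps is at most $b$. Its probability is at least
$$2N\,\mathbb P(X>a)\Big(1-\frac1{N\ell}\Big)^{2N(12\ell+1)}\ge\frac{c_1}{T_0},$$
where $c_1>0$ is an absolute constant. Condition on this event and on the index of the exceptional jump.

By Lemma 5.1(c), with probability at least $1-2/N$ the diameter at time $6\ell$ is at most $12\ell b$. The exceptional offspring then lands above $M_{6\ell}+18\ell b$. By Lemma 5.1(b), with further probability at least $1/2$, all particles at time $12\ell+1$ lie above $M_{6\ell}+12\ell b$.

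A particle that does not descend from the exceptional offspring lies at or below $M_{6\ell}+(6\ell+1)b$ at that time. So fixation has occurred. Hence $\mathbb P(\mathcal E_{3T_0})\ge c_1/(4T_0)$, which proves Proposition 2.6 in this case.

### 5.3 Truncation

Now suppose that $\mathbb P(X>a)\le1/(12NT_0)$. With probability at least $1/2$, all jumps in the first $3T_0$ steps are at most $a$. Conditionally on this, the jumps are independent, with the law of a variable $X^\circ$ obtained by conditioning $X$ on $X\le a$. It therefore suffices to show that $\mathbb P(\mathcal E_{3T_0})\ge T_0^{-2}/2$ for the $X^\circ$-process.

Put $\hat X=\max(X^\circ,-14\ell a)$. From time $6\ell$ onwards, run the $\hat X$-process alongside the $X^\circ$-process, with the same labels and the corresponding jumps.

Suppose that the two processes agree at some time, that the diameter is at most $12\ell a$, and that at least $N$ of the next jumps are at least $-K$. Then every offspring whose jump is at most $-14\ell a$ is killed in both processes, so they agree at the next time as well. By Lemma 5.1(a),(c), outside an event of probability $O(T_0/N)$, the diameter at time $6\ell$ is at most $12\ell a$ and the two processes agree for the next $2T_0$ steps.

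Put $R=(14\ell+1)a\le450\ell^2b$. The variable $(\hat X+14\ell a)/R$ lies in $[0,1]$. This affine change of the jumps does not affect the genealogy, and it turns a diameter of $12\ell a$ into one of at most $1$. By (2.2), the following lemma therefore completes the proof of Proposition 2.6.

**Lemma 5.3.** *For large $N$, the distribution of $(\hat X+14\ell a)/R$ is standard, with $x_0=(x_1+14\ell a)/R$.*

*Proof.* Condition (S1) holds because $\mathbb P(\hat X>x_1)\le q$. For (S2), we must show that the $\hat X$-process, started with diameter at most $DR$, satisfies
$$M_n-M_0\ge(x_1+\delta R)n \tag{5.1}$$
with probability at least $1-1/N$. Put $c_2=140(K+|x_1|)$.

**Case 1:** $b\le c_2\ell$. Let $Y_t$ be the position of the $N'$th highest particle, where $N'=\lfloor2^{-n_0}N\rfloor$. By monotonicity, the population at time $t+n_0$ dominates the unselected family of the $N'$ highest particles at time $t$, since that family has at most $N$ members.

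For each of these $N'$ particles, count its descendants after $n_0$ steps that have moved at least $yn_0$. The counts are i.i.d. and bounded by $2^{n_0}$. By Lemma 5.2, their mean is at least $3/2$ for large $N$. By Hoeffding's inequality, $Y_{t+n_0}\ge Y_t+yn_0$ except with probability exponentially small in $N$.

Iterating, we get $M_n-M_0\ge yn-O(DR)$ with probability at least $1-1/N$. In this case $DR=O(\ell^4)$ and $\delta R\to0$. Since $y>x_1$, (5.1) follows.

**Case 2:** $b>c_2\ell$. Here $b>K$, so $\mathbb P(\hat X\ge b)\ge1/(2N\ell)$. By Lemma 5.1(a), the sequence $L_t+Kt$ is non-decreasing up to time $n$, except with probability $ne^{-N/2}$.

Divide time into periods of length $7\ell$. With probability at least $1-e^{-1}$, a jump of size at least $b$ occurs in the first $\ell$ steps of a period. Let $s$ be the first time in the period at which this happens, so that $M_s\ge L_{s-1}+b$. By Lemma 5.1(b), with conditional probability at least $1/2$ we have $L_{s+6\ell}\ge L_{s-1}+b-6\ell K$. In that case we call the period successful.

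Whatever the past, each period is successful with probability at least $0.3$. So at least $n/(70\ell)$ periods are successful, except with probability $o(1/N)$. Each success raises $L_t+Kt$ by at least $b$. Hence, with probability at least $1-1/N$,
$$M_n-M_0\ge\frac{bn}{70\ell}-Kn-DR\ge x_1n+\frac{bn}{140\ell}-DR.$$
Since $\delta R\le450b/\ell^2$ and $D\le\delta n$, (5.1) follows. ∎

## 6 Proofs of Proposition 2.2 and Corollary 2.3

*Proof of Proposition 2.2.* Start all particles at $0$. Call a time-$s$ particle *maximal* if it lies at $sx_{\max}$, and let $Z_s$ be the number of maximal particles. Then $Z_0=N$ and $Z_{s+1}=\min(N,B)$, where $B$ is binomial with parameters $2Z_s$ and $p_*$.

If $p_*=1/2$, then
$$\mathbb E[(N-Z_{s+1})^2\mid Z_s]\le(N-Z_s)^2+N/2.$$
Optional stopping gives $\mathbb P(\min_{s\le t}Z_s<N/2)\le2t/N$. By monotonicity, the same bound holds for $p_*>1/2$.

Condition on $(Z_s)_{s\le t}$, and suppose that all these numbers are at least $N/2$. By symmetry, the maximal particles at time $s+1$ form a uniform subset, of size $Z_{s+1}$, of the $2Z_s$ offspring of the maximal particles at time $s$. These subsets are chosen independently for different $s$.

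Trace back two distinct, uniformly chosen maximal particles from time $t$. If their lines are still distinct at time $s+1$, they merge at time $s$ with probability $1/(2Z_s-1)\le1/(N-1)$. Hence
$$\mathbb P(\tau_N\le t)\le\frac{2t}N+\frac t{N-1}\le\frac{4t}N.\qquad∎$$

*Proof of Corollary 2.3.* Put $v=\mathcal X'(0)-\mathcal X(0)$. For $h\in[0,1]$, let $\mathcal X^h$ be the process started from $\mathcal X(0)+hv$, built from the same jumps and labels, and let $\tau_N^h$ be its fixation time.

As in Lemma 3.2, the vector $\mathcal X^h(t)$ is continuous and piecewise linear in $h$. For all but finitely many $h$, the derivative of the position of a particle is the coordinate of $v$ belonging to its time-$0$ ancestor. So the derivative of $\mathcal X^h(t)$ has oscillation at most $\operatorname{osc}(v)$, and its oscillation is zero if $\tau_N^h\le t$. Therefore
$$\operatorname{osc}\big(\mathcal X'(t)-\mathcal X(t)\big)\le\operatorname{osc}(v)\int_0^1\mathbf 1_{\{\tau_N^h>t\}}\,dh.$$
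Take expectations and apply Theorem 2.1. ∎

## 7 Glossary of notation

| Notation | Meaning | Section |
|---|---|---|
| $\ell$, $\tau_N$, $p_*$ | $\lceil\log_2N\rceil$; fixation time; mass at the top of the support | 1.2 |
| $\mathcal X(t)$, $L_t$, $M_t$ | population; its lowest and highest positions | 2.1 |
| $\mathcal C_t$, $z_i=p_i+X_i$ | offspring positions before selection | 2.3 |
| $D,k,\delta,\eta,w,n,\varepsilon,m,\lambda,\zeta,T_0$ | parameters, of polylogarithmic size | 2.3 |
| $\mathcal E_t$ | only one colour is present at time $t$ | 2.4 |
| $U_t$, $W_t$ | expected final position of the leader, with and without selection at time $t$ | 3.3 |
| $u_t(y)$, $r_t(i)$, $\varrho_t$ | value of an extra particle, of offspring $i$, and of the leader | 3.3 |
| $\omega_t$ | expected total value of an extra set of offspring | 4.1 |
| $\theta_t$, $\nu_s$, $Q$ | upper boundary; fictitious population; its weighting by final value | 4.3 |

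## References

[1] J. Bérard and J.-B. Gouéré. Brunet–Derrida behavior of branching-selection particle systems on the line. *Comm. Math. Phys.* 298 (2010).

[2] J. Bérard and P. Maillard. The limiting process of $N$-particle branching random walk with polynomial tails. *Electron. J. Probab.* 19 (2014), no. 22.

[3] J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. *Ann. Probab.* 41 (2013).

[4] N. Berestycki and L. Z. Zhao. The shape of multidimensional Brunet–Derrida particle systems. *Ann. Appl. Probab.* 28 (2018).

[5] É. Brunet and B. Derrida. Shift in the velocity of a front due to a cutoff. *Phys. Rev. E* 56 (1997).

[6] É. Brunet, B. Derrida, A. H. Mueller and S. Munier. Noisy traveling waves: effect of selection on genealogies. *Europhys. Lett.* 76 (2006).

[7] É. Brunet, B. Derrida, A. H. Mueller and S. Munier. Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. *Phys. Rev. E* 76 (2007).

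[8] P. P. Ghosh and B. Jahnel. Coexistence for competing branching random walks with identical asymptotic shape on $\mathbb Z^d$. arXiv:2512.09153.

[9] T. E. Harris. A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56 (1960).

[10] P. Maillard. Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. *Probab. Theory Related Fields* 166 (2016).

[11] C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. *Ann. Probab.* 23 (1995).

[12] S. Penington, M. I. Roberts and Z. Talyigás. Genealogy and spatial distribution of the $N$-particle branching random walk with polynomial tails. *Electron. J. Probab.* 27 (2022), no. 93.

[13] Z. Talyigás. *Branching processes with selection.* PhD thesis, University of Bath.

[14] J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. *J. Stat. Phys.* 60 (1990).
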